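\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\begin{document}

\begin{center}
{\Large Stable Solutions of the Ginzburg--Landau Equations\\
with a Prescribed Number of Vortices\\[3pt] up to the Superheating Field}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the Ginzburg--Landau functional with parameter $1/\ve$ and applied
magnetic field $b$ in a simply connected planar domain $\Omega$. For small $\ve$,
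for all $b$ up to any fixed fraction of the superheating field $H_{sh}/\ve$, and
for every integer
$$
1\le N\le \frac{b|\Omega|}{2\pi}-K\sqrt b,
$$
we construct a local minimizer with exactly $N$ zeros, all of degree one. This
proves the conjecture on stable states with prescribed vorticity, in a range
larger than the one formulated by Contreras and Jerrard. Their theorem covers
the conjectured vortex numbers for $b\lesssim\ve^{-1/12}$.

Following an idea of Berlyand and Rybalko, we minimize under weakly closed
constraints on bulk degrees and then show that the constraints are inactive. The
minimizer is compared only with modifications of itself, so no expansion of the
total energy is needed.
\end{abstract}

\section{Introduction and Main Results}

Let $\Omega\subset\R^2$ be a smooth, bounded, simply connected domain. This paper
concerns the Ginzburg--Landau (GL) equations
\begin{equation}\label{GL}
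\begin{cases}
-(\nabla-iA)^2u=\ve^{-2}u(1-|u|^2),\quad
-\nabla^\perp h=u\times(\nabla-iA)u&\text{in }\Omega,\\
n\cdot(\nabla-iA)u=0,\quad h=b&\text{on }\partial\Omega .
\end{cases}
\end{equation}
Here $u$ is the complex order parameter, $h=\curl A$ is the induced magnetic
field, and the constant $b>0$ (often written $h_{ex}$) is the applied field.
Solutions of \eqref{GL} are the critical points of
\begin{equation}\label{G}
G_\ve(u,A)=\frac12\int_\Omega|(\nabla-iA)u|^2+(h-b)^2+\frac{(1-|u|^2)^2}{2\ve^2}.
\end{equation}
We call a solution \emph{stable} if it is a local minimizer of $G_\ve$ in
$H^1(\Omega;\mathbb C)\times H^1(\Omega;\R^2)$.

Superconductors are hysteretic: one applied field can hold many different
numbers of vortices. The mean field model suggests that every number up to about
$b|\Omega|/2\pi$ occurs, as long as $b$ is below the superheating field, which is
of order $1/\ve$. Extending the known branches of stable solutions is one of the
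open problems in the book of Sandier and Serfaty \cite{SS}. Contreras and Jerrard
\cite[Sections 1 and 2.1]{CJ} state the full conjecture as the existence of a
stable solution with $N$ vortices whenever
\begin{equation}\label{conj}
K_1\le b\ll\frac1\ve,\qquad 1\le N\le\frac b{2\pi}\bigl(|\Omega|-b^{-1/4}\bigr).
\end{equation}

We recall the earlier results. Stable vortex states below the first critical
field were found by Du and Lin \cite{DL}. Serfaty \cite{Se} treated fixed $N$ and
$1\ll b\ll\ve^{-\sigma}$, $\sigma<1/2$. Unbounded numbers
$N\ll|\log\ve|^{1/2}$ were reached in \cite[Chapter 11]{SS}, and
$N\lesssim|\log\ve|$ by Contreras and Serfaty \cite{CS}. The strongest result
known to us is that of \cite{CJ}. It proves the conjecture under the additional
restrictions
$$
b\le k_1\ve^{-1/4},\qquad N\le k_2\,\ve^{-1/10}b^{-1/5}.
$$
Thus all $N$ in \eqref{conj} are covered only for $b\lesssim\ve^{-1/12}$, and $N$
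is at most of order $\ve^{-1/12}$. These constructions rest on asymptotic
expansions of the total energy. At the upper end of \eqref{conj} that energy is
almost of order $\ve^{-2}$, while the barrier that holds a vortex is at most of
order $|\log\ve|$.

To state our result we recall the superheating threshold of the limit problem
studied in \cite{BBC,Ch,BCM}. For $P\in\R^2$ with $|P|^2<4/27$, let $Q(P)$ be the
unique vector $V$ with $(1-|V|^2)V=P$ and $|V|^2<1/3$. A number $H_*>0$ is
\emph{subcritical} if the problem
\begin{equation}\label{meissner}
-\dv Q(\nabla H_M)+H_M=0\ \text{ in }\Omega,\qquad H_M=H_*\ \text{ on }\partial\Omega
\end{equation}
has a solution $H_M\in C^1(\overline\Omega)$ with $\max|\nabla H_M|^2<4/27$. Small
numbers are subcritical by the implicit function theorem. We denote by
$H_{sh}=H_{sh}(\Omega)$ the supremum of the subcritical numbers and refer to
$H_{sh}/\ve$ as the superheating field.

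\begin{thm}[Existence of stable solutions with $N$ vortices]\label{main}
For every $0<H_*<H_{sh}$ there are $K,\ve_0>0$ such that if
\begin{equation}\label{range}
0<\ve<\ve_0,\qquad 0<b\le \frac{H_*}{\ve},\qquad
1\le N\le\frac{b|\Omega|}{2\pi}-K\sqrt b,
\end{equation}
with $N$ an integer, then \eqref{GL} has a stable solution $(u,A)$ such that $u$
has exactly $N$ zeros. Each zero is nondegenerate and has degree $+1$.
\end{thm}

For $K_1\ge(2\pi K)^4$ the range \eqref{range} contains \eqref{conj}, so the
conjecture follows. Theorem \ref{main} also admits fields and vortex numbers of
order exactly $1/\ve$, and it reduces the gap below $b|\Omega|/2\pi$ from order
$b^{3/4}$ to order $b^{1/2}$. We make no claim about $N$ in the remaining gap.

The solutions come from a constrained problem. Enlarging $H_*$, we assume from now
on that it is subcritical. Put $P_*=\max|\nabla H_M|$ and
$V_*=\max|Q(\nabla H_M)|$, and fix $\rho_0>0$ with
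\begin{equation}\label{rho0}
2/3<\rho_0^2<1-V_*^2 .
\end{equation}
A constant $R\ge2$ depending on $\rho_0$ is fixed in \eqref{R} below. Set
$$
\ell=b^{-1/2},\qquad L=|\log\ve|,\qquad s=\ell/L^2,\qquad d(x)=\dist(x,\partial\Omega).
$$
For $a=(a_1,\dots,a_N)\in\Omega^N$ let $r_a(x)=\min_j|x-a_j|$, let $\theta_j$ be
the polar angle about $a_j$, and let $D_j=\{R\ve<|x-a_j|<2R\ve\}$. We write
$\rho=|u|$ and $v=\rho^{-2}\,u\times(\nabla-iA)u$. The class $\cA$ consists of the
triples $(u,A,a)$, with $(u,A)\in H^1\times H^1$, such that
\begin{gather}
|a_j-a_k|\ge s\quad(j\ne k),\qquad d(a_j)\ge\ell,\label{c1}\\
\rho_0\min\{1,r_a/(R\ve)\}\le\rho\le Rr_a/\ve\quad\text{a.e. in }\Omega,\label{c2}\\
\frac1{2\pi\log2}\int_{D_j}\frac{u\times\nabla u}{|u|^2}\cdot\nabla\theta_j=1,
\qquad j=1,\dots,N.\label{c3}
\end{gather}
The left hand side of \eqref{c3} is the bulk degree of Berlyand and Rybalko
\cite{BR}, evaluated for $u/|u|$ on the ring $D_j$. We study
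\begin{equation}\label{min}
\inf_{\cA}F_\ve,\qquad
F_\ve(u,A,a)=G_\ve(u,A)+\sum_{j=1}^N\bigl(\|v\|_{L^2(D_j)}-3\bigr)_+^2 .
\end{equation}
The last term will pay for filling in the core of a vortex that we remove.

\begin{thm}[The constraints are inactive]\label{inactive}
There are $K,\ve_0>0$ such that under \eqref{range} the infimum \eqref{min} is
attained, and for every minimizer $(u,A,a)$ the pair $(u,A)$ is a stable solution
of \eqref{GL}. The zeros of $u$ are $a_1,\dots,a_N$, and they are nondegenerate.
\end{thm}

Theorem \ref{main} is immediate from Theorem \ref{inactive} and \eqref{c3}. The
proof also describes the solutions.

\begin{thm}[Location and shape of the vortices]\label{shape}
The minimizers in Theorem \ref{inactive} satisfy $d(a_j)>3b^{-1/2}$ and
$|a_j-a_k|\ge cb^{-1/2}$ for $j\ne k$, where $c=c(\Omega,H_*)>0$. In a suitable
gauge near $a_j$, the maps $u(a_j+\ve\,\cdot)$ converge in $C^1_{loc}(\R^2)$ to the
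radial vortex of degree one as $\ve\to0$, uniformly in $b$, $N$ and $j$.
\end{thm}

Two ideas are taken from \cite{BR}, which deals with the semi-stiff problem
without magnetic field. The first is to impose the topology through bulk degrees,
which survive weak limits, and to show afterwards that the minimizer lies in the
interior of the class. The second is to build testing maps from the minimizer
itself by means of a Blaschke factor, and to compute the change of energy with the
potential of the current. In our problem this potential is $h$.

The proof runs as follows. In Section \ref{s3} we derive a linear equation for $h$
and find a vacant place for a vortex. In Section \ref{s4} we move one vortex with a
quotient of Blaschke factors. The change of energy is bounded with an error $O(1)$
that does not depend on $N$ or $b$. In Section \ref{s5} we combine this bound with
a Jensen formula to release \eqref{c1}. The separation argument there is a version
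of one due to Lieb for Coulomb systems (see \cite{RS}), which is also used in
\cite{CJ}. Section \ref{s6} releases \eqref{c2} away from the vortices. There
$\rho$ need not be close to $1$, and the main step is a monotonicity inequality
that requires only $\rho_0^2>2/3$. The cores are treated in Section \ref{s7}.

\section{Preliminaries}\label{s2}

We use the following conventions.
\begin{itemize}
\item $z\times w=\mathrm{Im}(\bar zw)$ and $\nabla^\perp=(-\partial_2,\partial_1)$.
\item $B(x,t)$ is an open disk. The \emph{cores} are $B_j=B(a_j,R\ve)$, and
$2B_j=B(a_j,2R\ve)$.
\item A point $y\in\Omega$ is \emph{vacant} if $d(y)\ge\ell$ and $r_a(y)\ge s$.
\item Positive constants $c,C,\alpha,\beta$, and those in $O(1)$, depend only on
$\Omega$ and $H_*$, and not on $K$. We always assume \eqref{range}, with $K$ large
and then $\ve_0$ small.
\end{itemize}
By \eqref{range},
\begin{equation}\label{scales}
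\ell\le C/K,\qquad N\le Cb,\qquad bs^2=L^{-4},\qquad \ve/s\le C\sqrt\ve\,L^2 .
\end{equation}
In particular, any positive power of $\ve/s$ times any power of $L$ tends to zero.
Standard estimates for scalar elliptic equations are used as in \cite{GT}.

\subsection{The radial vortex}

Let $E(w,B)=\int_B\frac12|\nabla w|^2+\frac14(1-|w|^2)^2$. A map
$w\in H^1_{loc}(\R^2;\mathbb C)$ is \emph{locally minimizing} if it minimizes $E$
in every disk for its own boundary values. Let $U=f(r)e^{i\theta}$ be the radial
solution of $-\Delta U=U(1-|U|^2)$. The function $f$ increases from $0$ to $1$,
$f'(0)>0$, and $1-f=O(r^{-2})$.

\begin{prop}[\cite{Sh,Sa,Mi}]\label{class}
The nonconstant locally minimizing maps are exactly $e^{i\gamma}U(\cdot-x_0)$,
$\gamma\in\R$, $x_0\in\R^2$, and their complex conjugates.
\end{prop}

We fix $R\ge2$ so large that
\begin{equation}\label{R}
\rho_0\min\{1,r/R\}<f(r)<Rr\quad(r>0),\qquad \rho_0/R<f'(0)<R .
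\end{equation}

\subsection{Minimization with prescribed bulk degrees}

\begin{lem}\label{EL}
The infimum \eqref{min} is attained. Every minimizer satisfies $\rho\le1$, and
there are $\sigma_j\in[0,2]$ such that, with
$m=\rho^2+\sum_j\sigma_j\mathbf 1_{D_j}$,
\begin{equation}\label{current}
mv=-\nabla^\perp h\ \text{ in }\Omega,\qquad h=b\ \text{ on }\partial\Omega,\qquad
\int_\Omega mv\cdot\nabla\zeta=0
\end{equation}
for all real $\zeta\in H^1_{loc}(\overline\Omega\setminus\{a_j\})$ with
$\rho\nabla\zeta\in L^2$. Outside the cores,
\begin{equation}\label{modulus}
-\Delta\rho+\rho|v|^2-\ve^{-2}(\rho-\rho^3)=\nu,\qquad
0\le\nu\le\rho|v|^2\mathbf 1_{\{\rho=\rho_0\}},
\end{equation}
weakly, with the Neumann condition on $\partial\Omega$. If $\eta$ is Lipschitz and
vanishes on the cores, then
\begin{equation}\label{pot}
\int_\Omega\eta^2\Bigl(|\nabla\rho|^2+\frac{1-\rho^2}{\ve^2}\Bigr)
\le C\int_\Omega\eta^2|v|^2+|\nabla\eta|^2 .
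\end{equation}
\end{lem}

\begin{proof}
Since $Ns^2\to0$, there are points satisfying \eqref{c1}. For these,
$u=\min\{1,r_a/(R\ve)\}\prod e^{i\theta_j}$ and $A=0$ are admissible. Take a
minimizing sequence in the Coulomb gauge $\dv A=0$, $A\cdot n=0$. Along a
subsequence $(u,A)$ converges weakly in $H^1\times H^1$ and a.e., and the points
converge. Conditions \eqref{c1} and \eqref{c2} pass to the limit. By \eqref{c2},
$v$ converges weakly in $L^2$ away from the limit points. Hence \eqref{c3} is
preserved and $F_\ve$ is lower semicontinuous. Replacing $\rho$ by
$\min\{\rho,1\}$ does not change $v$, so a minimizer has $\rho\le1$.

Variations of $A$ and the variations $ue^{it\zeta}$ give \eqref{current}, with
$\sigma_j=2(1-3/\|v\|_{L^2(D_j)})_+$. Put
$\Gamma=\rho|v|^2-\ve^{-2}(\rho-\rho^3)$. Outside the cores the upper bound in
\eqref{c2} is at least $4$, so $\rho$ may be increased there, and
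$-\Delta\rho+\Gamma\ge0$. Testing with $\eta^2/\rho$ gives \eqref{pot}. The upper
bound for $\nu$ is the Lewy--Stampacchia inequality. Indeed, for $\eta\ge0$ and
$\tau_\delta=\min\{1,(\rho-\rho_0)/\delta\}$, the variation
$\rho+t\eta\tau_\delta$ is allowed for both signs of $t$. It gives
$\int\tau_\delta(\nabla\rho\cdot\nabla\eta+\Gamma\eta)\le0$. As $\delta\to0$ we
obtain $-\Delta\rho+\Gamma\mathbf 1_{\{\rho>\rho_0\}}\le0$.
\end{proof}

From now on $(u,A,a)$ is a minimizer. We set $m=1$ outside $\Omega$. Then
$m\le3$, we have $m\ge\rho_0^2$ outside the cores, and $m$ is comparable to
$|x-a_j|^2/\ve^2$ in $B_j$.

\section{Properties of the induced field}\label{s3}

Let $\cH$ be the space of $\xi\in H^1_0(\Omega)$, extended by zero, with
$\int m^{-1}|\nabla\xi|^2<\infty$. For $\xi\in\cH$, the mean $\bar\xi(t)$ of $\xi$
over $\partial B(a_j,t)$ has a limit $\xi(a_j)$ as $t\to0$. In fact, by the
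Cauchy--Schwarz inequality,
\begin{equation}\label{point}
|\bar\xi(t)-\xi(a_j)|^2\le\frac1{4\pi^2}\int_{B(a_j,t)}\frac{m}{|x-a_j|^2}
\int_{B(a_j,t)}\frac{|\nabla\xi|^2}m .
\end{equation}
The first integral is at most $Ct^2/\ve^2$ for $t\le R\ve$, and at most $CL$ for
$t\le\operatorname{diam}\Omega$. With the Poincar\'e inequality on rings,
\eqref{point} gives
\begin{equation}\label{point2}
t^{-2}\int_{t<|x-a_j|<2t}m^{-1}|\xi-\xi(a_j)|^2\to0\qquad(t\to0).
\end{equation}
So $\xi(a_j)$ is the Lebesgue value of $\xi$, and it respects truncations and
products of bounded functions. Also by \eqref{point2}, the functions that are
constant near every $a_j$ are dense in $\cH$.

Cut-off functions have to be adapted to the weight. Let $\Pi$ be the
$2$-Lipschitz map that collapses each $B_j$ to $a_j$, stretches $D_j$ radially
over $2B_j$, and is the identity elsewhere. For Lipschitz $\eta$,
\begin{equation}\label{cutoff}
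m^{-1}|\nabla(\eta\circ\Pi)|^2\le C\|\nabla\eta\|_\infty^2 .
\end{equation}
We call $\eta\circ\Pi$ an \emph{adapted} cut-off function.

\begin{lem}\label{london}
For all $\xi\in\cH$,
\begin{equation}\label{weak}
\int_\Omega m^{-1}\nabla h\cdot\nabla\xi+h\xi=2\pi\sum_j\xi(a_j).
\end{equation}
Moreover $h\in C(\overline\Omega)$ and
\begin{equation}\label{maxp}
0\le h\le\max\{b,h(a_1),\dots,h(a_N)\}\le CbL .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{c2} and \eqref{c3}, $v=\nabla\varphi+\sum\nabla\theta_j-A$ with a single
valued $\varphi\in H^1_{loc}(\overline\Omega\setminus\{a_j\})$. Since
$m^{-1}\nabla h\cdot\nabla\xi=-v\cdot\nabla^\perp\xi$, integration by parts gives
\eqref{weak} when $\xi$ is constant near the $a_j$, and density gives it in
general. Note that $h-b\in\cH$, because $m^{-1}|\nabla h|^2=m|v|^2$. The first two
inequalities in \eqref{maxp} follow by testing with truncations of $h$. The choice
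$\xi=h-b$ gives
\begin{equation}\label{energy}
\int_\Omega m^{-1}|\nabla h|^2\le2\pi\sum_j(h(a_j)-b)+Cb^2 .
\end{equation}
By \eqref{point}, $|h(a_j)-b|^2\le CL\int m^{-1}|\nabla h|^2$. As $N\le Cb$, the
integral is at most $Cb^2L$, and the last inequality in \eqref{maxp} follows.
Continuity away from the $a_j$ is De Giorgi's theorem. Continuity at $a_j$ follows
from \eqref{point2} and the local maximum estimate on dyadic rings, on each of
which $m^{-1}$ is comparable to a constant larger than $1$.
\end{proof}

Let $A^j$ be $\nabla^\perp$ of the Newtonian potential of
$h\mathbf 1_{B(a_j,s/2)}$. In $B(a_j,s/2)$ we then have, with $\psi_j$ single valued,
\begin{equation}\label{gauge}
v=\nabla\theta_j+\nabla\psi_j-A^j,\quad \curl A^j=h,\quad \dv A^j=0,\quad
|A^j|\le CbLs\le1/s .
\end{equation}

The next lemma replaces the weak Harnack inequality, which we cannot quote because
$m^{-1}$ is unbounded.

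\begin{lem}\label{circle}
Let $k\le b$, let $S\subset\Omega$ be open with $h\ge k$ on $\partial S$, and put
$z=(k-h)_+\mathbf 1_S$ on $\R^2$. Let $x\in\overline\Omega$, $r\ge s$,
$M\ge\sup_{B(x,4r)}z$, and $w=M-z+br^2$. Then
$$
\max_{\partial B(x,t)}w+\int_{\partial B(x,t)}|\nabla w|\le Cw(x)
$$
for all $t$ in a subset of $(r,2r)$ of measure at least $r/2$.
\end{lem}

\begin{proof}
Let $\xi\ge0$ be a bounded, compactly supported function in $H^1(\R^2)$ with
$\int m^{-1}|\nabla\xi|^2<\infty$. Test \eqref{weak} with $\xi\min\{1,z/\delta\}$
and let $\delta\to0$. Since $h\le b$ where $z>0$, we get
\begin{equation}\label{sub}
\int m^{-1}\nabla z\cdot\nabla\xi\le b\int\xi .
\end{equation}
Take $\xi=\eta^2/w$ with an adapted cut-off function $\eta$. As $w\ge br^2$, this
gives $\int_{B(x,2r)}|\nabla\log w|^2\le C$. Hence
$\int_{\partial B(x,t)}|\nabla\log w|\le C$ for at least half of the $t\in(r,2r)$.

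It remains to bound $w_t=\min_{\partial B(x,t)}w$. For $\tau\ge0$, the function
$\xi=(w_t-\tau-w)_+\mathbf 1_{B(x,t)}$ satisfies
$\int|\nabla\xi|^2\le3b\int\xi$ by \eqref{sub}. Stampacchia's iteration then gives
$w_t-w\le Cbr^2$ in $B(x,t)$. Thus $w_t\le Cw(x)$.
\end{proof}

\begin{lem}\label{count}
If $t>0$ and $h\ge b-t$ on $\{d=\ell/2\}$, then
$2\pi N\ge\int_{\{d>\ell/2\}}h-Ct\sqrt b$.
\end{lem}

\begin{proof}
In $\{d\le\ell/2\}$ let $\xi$ be the truncation of $4d/\ell+(h-b)/t$ to $[0,1]$,
and let $\xi=1$ in the rest of $\Omega$. Then $\xi\in\cH$, $\xi(a_j)=1$ and
$\nabla h\cdot\nabla\xi\ge-4t/\ell^2$. The layer $\{d\le\ell/2\}$ has area at most
$C\ell$ and meets no core. Now use \eqref{weak} and $h\ge0$.
\end{proof}

Put $\lambda=\min_{\overline\Omega}h\le b$.

\begin{lem}\label{vacant}
Every point $x_0$ with $h(x_0)=\lambda$ is vacant.
\end{lem}

\begin{proof}
Lemma \ref{count} with $t=b-\lambda+1$ gives $2\pi N\ge b|\Omega|-Ct\sqrt b$. By
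\eqref{range}, $b-\lambda\ge cK-1$. We use Lemma \ref{circle} at $x_0$ with $k=b$,
$S=\Omega$ and $M=b-\lambda$. Then
\begin{equation}\label{w}
w=\min\{h,b\}-\lambda+br^2\ \text{ in }\Omega,\qquad
w=b-\lambda+br^2\ \text{ outside }\Omega .
\end{equation}
For $r=\ell$ we find a circle on which $w\le C$. If $K$ is large this circle lies
in $\Omega$. So does the disk it bounds, as $\Omega$ is simply connected. Hence
$d(x_0)\ge\ell$.

Now take $r=s$. By \eqref{c1}, the circles with radii in $(s,2s)$ that meet some
$2B_j$ account for a set of radii of measure at most $C\ve$. So we may choose the
circle $\partial B(x_0,t)$ to miss all $2B_j$. On it $h<b$, and the integral of
$|v|\le C|\nabla w|$ is at most $Cbs^2$. The circulation of $v$ along this circle
equals $2\pi N_t-\int_{B(x_0,t)}h$, where $N_t$ is the number of enclosed points
$a_j$. By \eqref{maxp}, $N_t\le CbLs^2=CL^{-3}$. Therefore $N_t=0$.
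\end{proof}

\section{Moving one vortex. Upper bounds for the field}\label{s4}

For $p\in\Omega$ let $\mathcal B_p$ be a conformal map of $\Omega$ onto the unit
disk with $\mathcal B_p(p)=0$, and let $g_p=-\log|\mathcal B_p|$ be the Green
function. We have
\begin{equation}\label{green}
\log_+\frac{d(p)}{|x-p|}\le g_p(x)\le\log\frac C{|x-p|},\qquad
|\nabla g_p(x)|\le\frac C{|x-p|}.
\end{equation}
By Koebe's theorem, $g_p(x)=\log(d(p)/|x-p|)+O(1)$ in $B(p,d(p)/2)$.

\begin{prop}\label{transfer}
For every $j$ and every vacant point $y$,
\begin{equation}\label{T}
h(a_j)-h(y)\le\frac12\log\frac{d(a_j)d(y)}{\ve^2}-g_{a_j}(y)+C .
\end{equation}
In particular,
\begin{equation}\label{top}
h(a_j)\le\lambda+L+C\le\lambda+2L,\qquad h\le b+L+C .
\end{equation}
\end{prop}

\begin{proof}
It is enough to prove \eqref{T} when $h(y)\le\lambda+L^2$. Indeed, \eqref{top}
then follows from Lemma \ref{vacant} and \eqref{maxp}. For the remaining $y$, the
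left hand side of \eqref{T} is below $2L-L^2$ and the right hand side is above
$-L$.

{\bf Step 1: The current near $y$.} In $B(y,s/2)$ the function $h-\lambda\ge0$
solves a uniformly elliptic equation with right hand side $-h$, and $s^2h\le1$. The
Harnack, H\"older and Caccioppoli inequalities give
\begin{equation}\label{neary}
\int_{B(y,t)}|v|^2\le CL^4(t/s)^\alpha,\qquad t\le s/8 .
\end{equation}
Let $W=\nabla^\perp(g_{a_j}-g_y)$, which is the gradient of the argument of
$\mathcal B_y/\mathcal B_{a_j}$. By \eqref{neary} and \eqref{scales},
$\int_{B(y,2R\ve)}(|v|^2+|v||W|)\le1$.

{\bf Step 2: The testing configuration.} We keep $A$, replace $a_j$ by $y$, and
define a map $u'$. Let $B_y=B(y,R\ve)$ and $\Omega'=\Omega\setminus(B_j\cup B_y)$.
The modulus of $u'$ is $\rho$ in $\Omega'$, $\max\{\rho,\rho_0\}$ in $B_j$, and
$\min\{\rho,|x-y|/(R\ve)\}$ in $B_y$. Outside $B_j$ its phase is that of
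$u\mathcal B_y/\mathcal B_{a_j}$, so that $v'=v+W$. The degree on $D_j$ is now zero,
hence $v'=\nabla\psi-A^j$ in $D_j$ with $\psi$ single valued. We extend $\psi$
harmonically into $B_j$ and define the phase there by $v'=\nabla\psi-A^j$. The new
triple belongs to $\cA$.

Fourier expansion shows that
$\int_{B_j}|\nabla\psi|^2\le\frac53\int_{D_j}|\nabla\psi|^2$: for the $k$-th mode
the best constant is $(4^{|k|}+1)/(4^{|k|}-1)$. With $X=\|v\|_{L^2(D_j)}$ we obtain
$\frac12\int_{B_j}|v'|^2\le\frac56(X+C)^2$.

{\bf Step 3: Comparison.} Recall that $|(\nabla-iA)u|^2=|\nabla\rho|^2+\rho^2|v|^2$.
The terms that involve only the modulus increase by at most $C$. By Step 1, the
integral $\int_{B_y}|u'|^2|v'|^2$ and the new penalty at $y$ are at most $C$. Each
other penalty is the squared distance of $v$ from a ball of $L^2(D_k)$, so its
gradient $\sigma_kv$ is $2$-Lipschitz. Minimality therefore gives
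\begin{multline*}
0\le\int_{\Omega'}\Bigl(\rho^2v\cdot W+\frac12|W|^2\Bigr)
+\sum_{k\ne j}\int_{D_k}\bigl(\sigma_kv\cdot W+|W|^2\bigr)\\
-\frac12\int_{B_j}\rho^2|v|^2+\frac56(X+C)^2-(X-3)_+^2+C .
\end{multline*}
By \eqref{c1} and \eqref{green}, $\sum_{k\ne j}\int_{D_k}|W|^2\le CL(\ve/s)^2\le1$.
By the upper bound in \eqref{c2}, $\int_{B_j}\rho^2|W|^2\le C$. Hence the terms
linear in $W$ differ from $\int_\Omega mv\cdot W$ by at most
$\frac12\int_{B_j}\rho^2|v|^2+CX+C$. Since $5/6<1$, the sum of all terms containing
$X$ is bounded above. We arrive at
$$
0\le\int_\Omega mv\cdot W+\frac12\int_{\Omega'}|W|^2+C .
$$
By \eqref{current}, the first integral equals
$\int\nabla(h-b)\cdot\nabla(g_y-g_{a_j})=2\pi(h(y)-h(a_j))$. Green's formula in
$\Omega'$ gives
$$
\frac12\int_{\Omega'}|W|^2=\pi\log\frac{d(a_j)d(y)}{\ve^2}-2\pi g_{a_j}(y)+O(1),
$$
and \eqref{T} follows.
\end{proof}

\begin{lem}\label{growth}
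For $x\in\overline\Omega$ and $r=r_a(x)$,
\begin{gather}
h(x)\le\lambda+C(L+br^2),\label{quad}\\
\int_{\Omega\cap B(x,r/2)}|v|^2\le C(L+br^2)^2\quad\text{if }r\ge8R\ve.\label{cacc}
\end{gather}
Each disk $B(a_j,2\ell)$ contains at most $CL$ of the points $a_k$, and
\begin{equation}\label{local}
\int_{\Omega\cap B(a_j,2\ell)}m|v|^2\le CL^2 .
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma \ref{circle}, with $w$ as in \eqref{w} and radius $\max\{r,s\}$, at the
point $a_j$ nearest to $x$. By \eqref{top} we get a circle enclosing $x$ on which
$w\le T:=C(L+br^2)$, and we may assume $T\ge2L$. If $b\le\lambda+T$, then
\eqref{quad} follows from \eqref{maxp} and \eqref{top}. Otherwise the circle and
its disk lie in $\Omega$, and $h\le\lambda+T$ on the circle. The function
$(h-\lambda-T)_+$, restricted to the disk, vanishes at every $a_k$. Testing
\eqref{weak} with it shows that it is zero. This proves \eqref{quad}.

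Next test \eqref{weak} with $\eta^2(h-k)$, where $\eta$ is an adapted cut-off
function. Take $k=\lambda$ if the support of $\eta$ lies in $\Omega$, and $k=b$
otherwise. In the second case \eqref{quad}, applied at a boundary point, bounds
$b-\lambda$. If $\eta$ is supported in $B(x,3r/4)$, then $|h-k|\le C(L+br^2)$ on its
support, and we obtain \eqref{cacc}.

Finally let $\eta=1$ on $B(a_j,2\ell)$, with support in $B(a_j,3\ell)$. Put
$X=\int\eta^2m^{-1}|\nabla h|^2$ and $Y=\sum_i\eta^2(a_i)$. The same test gives
$X\le CL^2+CLY$. Testing with $\eta^2\min\{1,2d/\ell\}$ gives $Y\le C\sqrt X+CL$.
Hence $X\le CL^2$ and $Y\le CL$.
\end{proof}

\section{Location of the vortices}\label{s5}

We first remove the logarithms from \eqref{local} on small disks. Let
$t_1=\sqrt{\ve s}$.

\begin{lem}\label{core}
The function $\psi_j$ in \eqref{gauge} satisfies
$\int_{B(a_j,t_1)}m|\nabla\psi_j|^2\le C$. For $2R\ve\le t\le t_1/4$,
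\begin{equation}\label{ring}
\int_{t<|x-a_j|<2t}\Bigl(|v|^2+\frac{1-\rho^2}{\ve^2}\Bigr)\le C .
\end{equation}
\end{lem}

\begin{proof}
Write $r=|x-a_j|$ and $I(t)=\int_{r<t}m|\nabla\psi_j|^2$. By \eqref{local},
$I(s/2)\le CL^2$. Let $2R\ve\le t\le s/8$. From \eqref{pot} and \eqref{gauge},
\begin{equation}\label{ring0}
\int_{t<r<2t}(1-\rho^2)\le C\ve^2(1+I(4t)).
\end{equation}
This integral is also at most $Ct^2$, hence at most $C\ve t(1+I(4t))^{1/2}$. Let
$m_0=\mathbf 1_{\{r>2R\ve\}}$. Summation over dyadic rings gives
$$
\int_{r<2t}\frac{(m-m_0)^2}{m\,r^2}\le C(1+I(4t))^{1/2}.
$$
The field $m_0\nabla\theta_j$ is divergence free. So \eqref{current} gives, for
$\zeta$ supported in $\{r\le2t\}$,
$$
\int m\nabla\psi_j\cdot\nabla\zeta=\int\bigl(mA^j-(m-m_0)\nabla\theta_j\bigr)\cdot\nabla\zeta .
$$
Take $\zeta=\eta^2(\psi_j-k)$, where $\eta=1$ for $r\le t$ and $k$ is the mean of
$\psi_j$ on $\{t<r<2t\}$. The Poincar\'e inequality on this ring yields
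$$
I(t)\le C\bigl(I(2t)-I(t)\bigr)+C(1+I(4t))^{1/2}.
$$
Filling the hole and using Young's inequality, we get $I(t)\le\vartheta I(4t)+C$
with a constant $\vartheta<1$. By iteration $I(t)\le C+CL^2(t/s)^\alpha$. Thus
$I(t_1)\le C$ by \eqref{scales}, and \eqref{ring} follows from \eqref{gauge} and
\eqref{ring0}.
\end{proof}

\begin{lem}[Jensen formula]\label{jensen}
Let $\bar h(t)$ be the mean of $h$ over $\partial B(a_j,t)$. For
$2R\ve\le t\le\ell$,
\begin{equation}\label{J}
h(a_j)-\bar h(t)=\log\frac t\ve+\sum_{k\ne j}\log_+\frac t{|a_k-a_j|}+O(1).
\end{equation}
\end{lem}

\begin{proof}
Let $N_\tau$ be the number of points $a_k$ in $B(a_j,\tau)$. By \eqref{current}
and Stokes' formula, for a.e. $\tau$,
$$
h(a_j)-\bar h(t)=\frac1{2\pi}\int_{B(a_j,t)}mv\cdot\nabla\theta_j,\qquad
\int_{\partial B(a_j,\tau)}v\cdot\nabla\theta_j
=\frac1\tau\Bigl(2\pi N_\tau-\int_{B(a_j,\tau)}h\Bigr).
$$
We compare the first integral with the integral of the second expression over
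$2R\ve<\tau<t$.

The disk $2B_j$ contributes $O(1)$ by Lemma \ref{core}. Let $Z$ be the set of radii
whose circles meet some $2B_k$, $k\ne j$. These radii exceed $s/2$, and
$|Z|\le CL\ve$ by Lemma \ref{growth}. By \eqref{local}, their contributions to the
two integrals are at most $Cs^{-1}L(\ell L\ve)^{1/2}$ and $CL^2\ve/s$. Both tend to
zero.

On the other circles $m=\rho^2$, so it remains to bound the integral of
$(1-\rho^2)|v||\nabla\theta_j|$ over them. By \eqref{ring}, a dyadic ring of radius
$\tau\le t_1/4$ contributes at most $C\ve/\tau$, and these terms sum to $O(1)$. By
\eqref{pot} and Lemma \ref{growth}, the integral of $1-\rho^2$ over
$B(a_j,\ell)\setminus\bigcup2B_k$ is at most $C\ve^2L^2$. So the radii above
$t_1/4$ contribute at most $C\ve L^2/t_1\to0$.

This proves \eqref{J} with the additional term $-J(t)$ on the right, where
$$
J(t)=\int_0^t\tau\bar h(\tau)\log\frac t\tau\,d\tau,\qquad0\le J(t)\le J(\ell).
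$$
Together with \eqref{top} it gives $\bar h(t)\le b+\log(1/t)+J(\ell)+C$. For
$t<2R\ve$ this bound holds by \eqref{top} alone. Therefore
$J(\ell)\le C\ell^2(b+\log(1/\ell)+J(\ell)+1)$. Since $\ell\le C/K$, we conclude
that $J(\ell)\le C$.
\end{proof}

\begin{prop}\label{position}
We have $d(a_j)>3\ell$ and $|a_j-a_k|\ge c\ell$ for all $j$ and all $k\ne j$.
\end{prop}

\begin{proof}
Suppose that $d(a_j)\le3\ell$, and put $k_0=h(a_j)-\log(\ell/\ve)$. By \eqref{T},
\begin{equation}\label{low}
h(y)\ge k_0-C-\tfrac12\log(d(y)/\ell)\quad\text{for all vacant }y .
\end{equation}

{\bf Step 1: A lower bound along the whole boundary.} Every component of
$\bigcup B(a_i,s)$ has diameter at most $\ell$. Otherwise some disk $B(a_i,\ell)$
would contain at least $c\ell/s=cL^2$ of the points, against Lemma \ref{growth}.
Let $S$ be the union of $\{x\in\Omega:d<\ell\}$ and of the components that meet
$\{d<30\ell\}$. Then $S\subset\{d<31\ell\}$, and all points of
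$\Omega\cap\partial S$ are vacant. By \eqref{low},
$h\ge k:=\min\{b,k_0-C\}$ on $\partial S$.

Apply Lemma \ref{circle} to $z=(k-h)_+\mathbf 1_S$ at a maximum point in
$\overline S$, with $M=\max z$ and $r=31\ell$. The circle it provides encloses a
point of $\partial\Omega$, so it is not contained in $\Omega$. Thus $z$ vanishes
somewhere on it, and $M\le Cbr^2\le C$. Points of $\{d<30\ell\}$ outside $S$ are
vacant. Hence
\begin{equation}\label{strip}
h\ge k-C\quad\text{in }\{d<30\ell\}.
\end{equation}

{\bf Step 2: $k\ge b-C$.} By \eqref{J} there is $x\in\partial B(a_j,\ell/2)$ with
$h(x)\le k_0+C$. Apply Lemma \ref{circle} at $x$ to $z=(b-h)_+$, with $r=4\ell$. By
\eqref{strip} we may take $M=b-k+C$. Then $w(x)\le\min\{h(x),b\}-k+C\le C$. Again
the circle leaves $\Omega$, and $w\ge M$ outside $\Omega$. So $M\le C$, as claimed.

{\bf Step 3: Counting.} We now know that $h\ge b-C$ in $\{d<30\ell\}$. By
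\eqref{low}, $h\ge b-C\log(1/\ell)$ at vacant points. The rest of $\Omega$ has area
at most $\pi Ns^2\le CL^{-4}$, and there $h\ge\lambda\ge h(a_j)-2L\ge b-3L$. Lemma
\ref{count} gives $2\pi N\ge b|\Omega|-C\sqrt b$. For large $K$ this contradicts
\eqref{range}. Thus $d(a_j)>3\ell$.

{\bf Step 4: Separation.} Since $CLs<\ell/2$, there is $t\in(\ell/2,\ell)$ such that
all $y\in\partial B(a_j,t)$ are vacant. For these $y$ we have $d(y)\le2d(a_j)$, so
\eqref{T} and \eqref{green} give $h(a_j)-h(y)\le\log(t/\ve)+C$. Averaging over the
circle and using \eqref{J}, we find $\sum_{i\ne j}\log_+(t/|a_i-a_j|)\le C$.
\end{proof}

The constant $K$ is fixed from now on.

\section{Asymptotic behavior away from the vortices}\label{s6}

\subsection{A uniform continuity estimate}

Let $x\in\overline\Omega$ and $r=r_a(x)\ge8R\ve$. Use Lemma \ref{core} if
$r\le t_1/2$, and \eqref{cacc} with $\ve b\le H_*$ otherwise. Together with
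\eqref{pot} this gives
\begin{equation}\label{avg}
\frac1{r^2}\int_{\Omega\cap B(x,r/4)}\ve^2|v|^2+\ve^2|\nabla\rho|^2+(1-\rho^2)
\le C\Bigl(\frac\ve r+r^2\Bigr)\le C .
\end{equation}

\begin{lem}\label{holder}
There are $c,\beta>0$ such that if $r=r_a(x)$ and $\ve\le t\le cr$, then
$$
\int_{\Omega\cap B(x,cr)}|\nabla\rho|^2+\ve^2|\nabla v|^2\le C,\qquad
\osc_{\Omega\cap B(x,t)}\rho\le C(t/r)^\beta .
$$
\end{lem}

\begin{proof}
{\bf Step 1: Reflection.} Let $\Phi$ map the unit disk conformally onto $\Omega$,
and put $\Phi(z)=\Phi(1/\bar z)$ for $1<|z|<2$. The function $q=|\det D\Phi|$ is
Lipschitz and bounded below. We pull back $\rho$ and the $1$-form $v$ by $\Phi$ and
keep their names. Let $B$ be a disk about the preimage of $x$ in the closed unit
disk, with radius a small fixed multiple of $r$. By Lemma \ref{EL}, including the
natural boundary conditions, and by \eqref{top}, we have in $B$
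\begin{equation}\label{sys}
\dv(\rho^2v)=0,\quad|\curl v|\le\frac C\ve,\quad
-\Delta\rho+\rho|v|^2-\frac q{\ve^2}(\rho-\rho^3)=\nu,
\end{equation}
with $\nu$ as in \eqref{modulus}. Write $v=\nabla\varphi+Y$, where $Y$ is
$\nabla^\perp$ of the Newtonian potential of $\mathbf 1_B\curl v$. Then
$|Y|\le Cr/\ve$ and $\|\nabla Y\|_{L^4}^2\le Cr/\ve^2$. By \eqref{avg},
\begin{equation}\label{start}
\int_B|\nabla\varphi|^2+|\nabla\rho|^2\le Cr^2/\ve^2 .
\end{equation}

{\bf Step 2: Monotonicity.} For a small vector $e$ write $\delta g=g(\cdot+e)-g$ and
$\av g=\frac12(g(\cdot+e)+g)$. Put $\chi=\delta\rho$, $p=\av\rho$ and $w=\av v$. We
claim that for a cut-off function $\eta$ in $B$ and any constant $k$,
\begin{equation}\label{mono}
\int\eta^2\Bigl(|\delta v|^2+\frac{\chi^2}{\ve^2}\Bigr)\le
C\int|\nabla\eta|^2\bigl(\chi^2+(\delta\varphi-k)^2\bigr)
+\eta^2\Bigl(|\delta Y|^2+\frac{|e|^2}{\ve^2}\Bigr).
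\end{equation}
Apply $\delta$ to the first and third equations of \eqref{sys}, test with
$\eta^2(\delta\varphi-k)$ and $\eta^2\chi$ respectively, and add. As $\nu$ is
carried by the set where $\rho$ takes its least allowed value,
$-\chi\,\delta\nu=2|\chi|\av\nu$. Moreover
\begin{align*}
\chi\,\delta(\rho|v|^2)+\delta(\rho^2v)\cdot\delta v
&=\chi^2\av{|v|^2}+4p\chi\,w\cdot\delta v+\av{\rho^2}|\delta v|^2\\
&\ge|p\,\delta v+2\chi w|^2-3\chi^2|w|^2,
\end{align*}
and $\chi\,\delta(q(\rho^3-\rho))\ge q(3p^2-1)\chi^2-C|e||\chi|$. We obtain
\begin{equation}\label{m1}
\int|\nabla(\eta\chi)|^2+\eta^2\Bigl(|p\,\delta v+2\chi w|^2-3\chi^2|w|^2
+\frac q{\ve^2}(3p^2-1)\chi^2+2|\chi|\av\nu\Bigr)\le\mathcal R,
\end{equation}
where
$$
\mathcal R=\int\chi^2|\nabla\eta|^2+C\eta^2\frac{|e||\chi|}{\ve^2}
+\bigl(|\delta v|+2|\chi w|\bigr)\bigl(\eta^2|\delta Y|+2\eta|\nabla\eta||\delta\varphi-k|\bigr).
$$
We have no pointwise bound on $w$, so the negative term in \eqref{m1} has to be
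absorbed by the gradient term. Let $\gamma=\frac43\sqrt{2/3}>1$. Picone's
inequality for the positive function $\gamma-p$ reads
$$
\int|\nabla(\eta\chi)|^2\ge\int\eta^2\chi^2\frac{\Delta p}{\gamma-p}.
$$
Here $\Delta p\in L^1$, and by \eqref{sys} and the concavity of $\rho-\rho^3$,
$$
\Delta p\ge\rho_0|w|^2-\ve^{-2}\bigl(q(p-p^3)+C|e|\bigr)-\av\nu .
$$
Insert this into \eqref{m1}. The term with $|e|$ is of a type already present in
$\mathcal R$. The coefficients of $\chi^2|w|^2$, of $q\chi^2/\ve^2$ and of
$|\chi|\av\nu$ become, respectively,
$$
\frac{\rho_0}{\gamma-p}-3,\qquad\frac{3\gamma p^2-2p^3-\gamma}{\gamma-p},\qquad
2-\frac{|\chi|}{\gamma-p}.
$$
The first is at least $(4\rho_0-3\gamma)/(\gamma-\rho_0)$, which is positive by
\eqref{rho0}. The numerator of the second vanishes at $p=\sqrt{2/3}$ and increases
on $(0,\gamma)$, so the second is at least $c>0$ for $\rho_0\le p\le1$. The third is
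nonnegative because $|\chi|\le2(1-p)$. Hence
$c\int\eta^2(|\delta v|^2+\chi^2|w|^2+\chi^2/\ve^2)\le\mathcal R$, and Young's
inequality gives \eqref{mono}.

{\bf Step 3: Iteration.} Consider disks $B_t$ of radius $t$ with a common center in
$\frac12B$, and let $I(t)=|e|^{-2}\int_{B_t}(\ve^2|\delta v|^2+\chi^2)$. By
\eqref{mono} with $k=0$ and by \eqref{start}, $I(c_1r)\le C$ for a fixed $c_1>0$.
For $\ve\le t\le c_1r/2$, take $\eta=1$ on $B_t$ with support in $B_{2t}$, and let
$k$ be the mean of $\delta\varphi$ on $B_{2t}\setminus B_t$. Since
$\ve^2\int_{B_{2t}}|\delta Y|^2\le C|e|^2tr$ and $r\le C$, the Poincar\'e inequality
gives
$$
I(t)\le C\bigl(I(2t)-I(t)\bigr)+Ct/r .
$$
We fill the hole, iterate, and let $e\to0$. The result is
\begin{equation}\label{morrey}
\int_{B_t}\ve^2|\nabla v|^2+|\nabla\rho|^2\le C(t/r)^\alpha,\qquad\ve\le t\le c_1r .
\end{equation}
By the Poincar\'e inequality on dyadic disks, the means of $\rho$, and of $\ve v$,
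over $B_\ve$ and $B_t$ differ by at most $C(t/r)^{\alpha/2}$. Rescale $B_\ve$ to
unit size. Then $\ve v$ is bounded in $H^1$, hence in $L^8$, so $\Delta\rho$ is
bounded in $L^4$ by \eqref{sys}. Thus $\nabla\rho$ is bounded on the disk of half
the radius. By \eqref{morrey} its $L^4$ norm there, and so the oscillation of
$\rho$, is at most $C(\ve/r)^{\alpha/4}$. The lemma follows with $\beta=\alpha/4$.
\end{proof}

\subsection{The current remains subcritical}

In the rest of the paper we take limits along arbitrary sequences $\ve\to0$, with
$b$, $N$ and the minimizer depending on $\ve$. We pass to subsequences freely.

\begin{prop}\label{far}
Let $x_\ve\in\overline\Omega$ and $r_a(x_\ve)/\ve\to\infty$. Then
$\liminf\rho^2(x_\ve)\ge1-V_*^2$. If also $r_a(x_\ve)\to0$, then $\rho(x_\ve)\to1$.
\end{prop}

\begin{proof}
Let $r=r_a(x_\ve)$. For small fixed $\tau$, Lemma \ref{holder} with $t=\tau r$ and
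\eqref{avg} give $1-\rho(x_\ve)\le C\tau^\beta+C\tau^{-2}(\ve/r+r^2)$. This proves
the second statement. We may therefore assume that $r$ is bounded away from zero.

{\bf Step 1: The limit problem.} We may assume that $\ve b\to H_0\le H_*$ and
$\ve\lambda\to\Lambda$, that $\{a_1,\dots,a_N\}$ converges to a compact set $\Sigma$
in the Hausdorff distance, and that $x_\ve\to x_0\notin\Sigma$. By \eqref{energy}
and \eqref{top}, $\ve h$ converges weakly in $H^1$ to a function $H$ with trace
$H_0$. By \eqref{top} and \eqref{quad},
$$
\Lambda\le H\le H_0,\qquad H\le\Lambda+C\dist(\cdot,\Sigma)^2 .
$$
On compact subsets of $\overline\Omega\setminus\Sigma$, Lemma \ref{holder} shows
that $\ve v\to V$ in $L^4$, and that $\rho\to\rho_\infty$ and $\ve h\to H$
uniformly, with continuous limits. In particular $H\in C(\overline\Omega)$ and
$H=\Lambda$ on $\Sigma$. Multiply \eqref{modulus} by $\ve^2$. In the limit,
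$|V|^2-1+\rho_\infty^2$ is nonnegative and vanishes where $\rho_\infty>\rho_0$. Thus
$$
\rho_\infty^2=\max\{\rho_0^2,1-|V|^2\},\qquad\rho_\infty^2V=-\nabla^\perp H
\quad\text{in }\Omega\setminus\Sigma .
$$
By \eqref{rho0}, $t\mapsto t\max\{\rho_0^2,1-t^2\}$ is strictly increasing. So
$V\mapsto\max\{\rho_0^2,1-|V|^2\}V$ has a monotone inverse $\tilde Q$ of linear
growth, and $\tilde Q(P)=Q(P)$ for $|P|\le P_*$. It suffices to prove that
$|\nabla H|\le P_*$, since then $|V|\le V_*$. This is clear if $\Lambda=H_0$. Assume
$\Lambda<H_0$, so that $\Sigma\subset\Omega$. We claim that
\begin{equation}\label{limit}
-\dv\tilde Q(\nabla H)+H\ge0\ \text{ in }\Omega,\quad
\text{with equality in }\Omega\setminus\Sigma .
\end{equation}

The equality follows from \eqref{weak}. For the inequality, take a nonnegative
$\xi\in C_c^\infty(\Omega)$ and test \eqref{weak} with $\ve\,\xi\circ\Pi$. The right
hand side is nonnegative, and we can pass to the limit outside the
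$\delta$-neighborhood $\Sigma_\delta$ of $\Sigma$. For small fixed $\delta$ and small
$\ve$, \eqref{quad} gives $h<k:=\lambda+C\delta^2/\ve<b$ in $\Sigma_\delta$. Testing
\eqref{weak} with $(k-h)_+$ yields
$$
\ve^2\int_{\{h<k\}}m^{-1}|\nabla h|^2\le\ve^2\int_\Omega h(k-h)_+\le C\delta^2 .
$$
By \eqref{cutoff}, the gradient term over $\Sigma_\delta$ is therefore at most
$C\delta\|\nabla\xi\|_\infty$. Since $\nabla H=0$ a.e. on $\Sigma$, we obtain
\eqref{limit} as $\delta\to0$.

{\bf Step 2: The gradient bound.} By \eqref{meissner}, $H_M-(H_*-H_0)$ is a
subsolution of the equation in \eqref{limit}, with boundary value $H_0$. The
comparison principle gives
$$
H\ge H_M-H_*+H_0\ge H_0-P_*d .
$$
Extend $H$ by $H_0$ outside $\Omega$. For $e\in\R^2$ and $\delta>0$ let
$H_e=H(\cdot+e)$ and $z=(H_e-H-P_*|e|-\delta)_+$. If $x\notin\Omega$ or
$x+e\in\Sigma$, then $H_e(x)\le H(x)$. If $x\in\Omega$ and $x+e\notin\Omega$, then
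$H_e(x)-H(x)\le P_*d(x)\le P_*|e|$. So $z$ has compact support in the open set where
$x\in\Omega$ and $x+e\in\Omega\setminus\Sigma$. By \eqref{limit},
$$
\int\bigl(\tilde Q(\nabla H_e)-\tilde Q(\nabla H)\bigr)\cdot\nabla z+(H_e-H)z\le0 .
$$
As $\tilde Q$ is monotone, $z=0$. Thus $H$ is $P_*$-Lipschitz.
\end{proof}

By Proposition \ref{far} and \eqref{rho0}, there are $T_0\ge4R$ and
$\rho_1>\rho_0$ such that for small $\ve$
\begin{equation}\label{slack}
\rho\ge\rho_1\quad\text{in }\{r_a\ge T_0\ve\}.
\end{equation}
In this region $\nu=0$ and $m=\rho^2$, so the first equation of \eqref{GL} and its
boundary condition hold there.

\section{Proof of Theorems \ref{inactive} and \ref{shape}}\label{s7}

Near $a_j$ we use the gauge \eqref{gauge}, and we set $u_\ve(x)=u(a_j+\ve x)$ and
$A_\ve(x)=\ve A^j(a_j+\ve x)$. Then $\dv A_\ve=0$ and $|A_\ve|\le\ve/s\to0$. Let
$E_\ve$ be the functional $E$ with $\nabla$ replaced by $\nabla-iA_\ve$. The index
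$j$ may depend on $\ve$.

\begin{lem}\label{blow}
Along a subsequence, $u_\ve\to e^{i\gamma}U$ in $C^1_{loc}(\R^2)$ for some
$\gamma\in\R$. For each fixed $T>T_0$ and small $\ve$, the map $u_\ve$ minimizes
$E_\ve$ in $B(0,T)$ for its boundary values, without any constraint.
\end{lem}

\begin{proof}
{\bf Step 1: The limit near infinity.} For $|x|>T_0$ the maps $u_\ve$ solve the GL
equation and $|u_\ve|\le1$. So they are bounded in $W^{2,4}_{loc}$ there and converge
in $C^1_{loc}$ to a solution $u_\infty=\rho_\infty e^{i(\theta+\psi)}$. By Lemma
\ref{core}, $\nabla\psi\in L^2(\{|x|>T_0\})$ and $\int_{C_T}(1-\rho_\infty^2)\le C$,
where $C_T=\{T<|x|<2T\}$. By the second statement of Proposition \ref{far} and a
diagonal argument, $\rho_\infty\to1$ at infinity. Testing the equation for
$\rho_\infty$ with $\eta^2(1-\rho_\infty)$ gives
$$
\int\eta^2|\nabla\rho_\infty|^2\le
C\int(1-\rho_\infty)\bigl(|\nabla\eta|^2+\eta^2|\nabla(\theta+\psi)|^2\bigr).
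$$
Altogether,
$$
\int_{C_T}|\nabla\rho_\infty|^2+(1-\rho_\infty^2)^2+|\nabla\psi|^2\to0
\qquad(T\to\infty).
$$
The same holds for $U$, with $\psi=0$. Let $\gamma_T$ be the mean of $\psi$ on $C_T$.
Interpolate the moduli and the phases of $u_\infty$ and $e^{i\gamma_T}U$ linearly in
$|x|$ across $C_T$, in either order. By the Poincar\'e inequality the resulting map
has energy $\pi\log2+o(1)$ in $C_T$, as do $u_\infty$ and $U$.

{\bf Step 2: The limit is the radial vortex.} Replace $u_\ve$ by $e^{i\gamma_T}U$ in
$B(0,T)$, and interpolate in the same way to $u_\ve$ across $C_T$. By \eqref{R} and
\eqref{slack} the new triple is in $\cA$. Its $j$-th penalty vanishes for small
$\ve$, because
\begin{equation}\label{three}
\|\nabla\theta_j\|_{L^2(D_j)}=\sqrt{2\pi\log2}<3 .
\end{equation}
By minimality $u_\ve$ is bounded in $H^1_{loc}(\R^2)$. Its weak limit extends
$u_\infty$ to $\R^2$ and satisfies
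$$
E(u_\infty,B(0,2T))\le E(U,B(0,2T))+o(1)\qquad(T\to\infty).
$$
Let $w$ agree with $u_\infty$ outside a compact set. Interpolating in the opposite
order and using that $U$ is locally minimizing, we get
$E(w,B(0,2T))\ge E(U,B(0,2T))-o(1)$. The difference
$E(w,B(0,2T))-E(u_\infty,B(0,2T))$ does not depend on large $T$, so it is
nonnegative. Thus $u_\infty$ is locally minimizing. It has degree one, and
$|u_\infty|\le R|x|$ by \eqref{c2}. Proposition \ref{class} gives
$u_\infty=e^{i\gamma}U$.

{\bf Step 3: Removing the constraint.} Fix $T>T_0$, and let $w_\ve$ be any minimizer
of $E_\ve$ in $B(0,T)$ with the boundary values of $u_\ve$. Then $|w_\ve|\le1$, and
$w_\ve$ is bounded in $W^{2,4}(B(0,T))$ by Step 1. Any $C^1$ limit of $w_\ve$
minimizes $E$ with the boundary values of $e^{i\gamma}U$. Extended by
$e^{i\gamma}U$, it is locally minimizing, so it equals $e^{i\gamma}U$ by Proposition
\ref{class}. Hence $w_\ve\to e^{i\gamma}U$ in $C^1(\overline{B(0,T)})$.

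For small $\ve$, therefore, $w_\ve$ has a single zero $x_\ve\to0$, and
$|w_\ve(x)|/|x-x_\ve|$ converges uniformly to $f(|x|)/|x|$. Replace $u_\ve$ by
$w_\ve$ in $B(0,T)$, and $a_j$ by $a_j+\ve x_\ve$. The new triple satisfies
\eqref{c3}, satisfies \eqref{c2} by \eqref{R}, and satisfies \eqref{c1} by Proposition
\ref{position}. Its $j$-th penalty vanishes by \eqref{three}, and the others are
unchanged. Minimality gives $E_\ve(u_\ve,B(0,T))\le E_\ve(w_\ve,B(0,T))$. So $u_\ve$
is itself a possible choice of $w_\ve$, which proves both assertions.
\end{proof}

The sequences $\ve$, $b$, $N$, $j$ were arbitrary, and a constant phase is a gauge
transformation. So Theorem \ref{shape} follows from Proposition \ref{position} and
Lemma \ref{blow}.

\begin{proof}[Proof of Theorem \ref{inactive}]
Existence is Lemma \ref{EL}. Let $\ve$ be small; it is now fixed. By Lemma
\ref{blow} and \eqref{three}, $\|v\|_{L^2(D_j)}<3$ for all $j$, so $m=\rho^2$. Then
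\eqref{current}, \eqref{slack} and Lemma \ref{blow} show that $(u,A)$ solves
\eqref{GL}. In the Coulomb gauge $A$ is bounded and
$u\in W^{2,4}(\Omega)\subset C^1(\overline\Omega)$. The zeros of $u$ are the $a_j$ by
\eqref{c2}, and they are nondegenerate by Lemma \ref{blow}.

By Proposition \ref{position} the inequalities \eqref{c1} are strict. By Lemma
\ref{blow}, \eqref{R} and \eqref{slack}, the ratios of $\rho$ to the two bounds in
\eqref{c2} stay away from $1$. Hence, if $(u',A')$ is close to $(u,A)$ in
$C^1(\overline\Omega)\times H^1$, then $u'$ has exactly $N$ zeros $a'$, the triple
$(u',A',a')$ is in $\cA$, and its penalty is zero. Consequently
\begin{equation}\label{C1}
G_\ve(u',A')\ge G_\ve(u,A)\quad\text{for $(u',A')$ near $(u,A)$ in }C^1\times H^1 .
\end{equation}

We pass from $C^1$ to $H^1$ in the manner of Brezis and Nirenberg \cite{BN}. Let
$(u_\delta,A_\delta)$ minimize $G_\ve$ among pairs in the Coulomb gauge with
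$\|u'-u\|_{L^2}\le\delta$. Projection onto the unit disk shows that
$|u_\delta|\le1$. The second equation of \eqref{GL} holds for this pair, so
$A_\delta$ is bounded in $H^2$. As $\delta\to0$ we have $u_\delta\rightharpoonup u$ in
$H^1$, and any limit $A'$ of $A_\delta$ satisfies $G_\ve(u,A')\le G_\ve(u,A)$. The
functional $G_\ve(u,\cdot)$ is strictly convex in the Coulomb gauge and $A$ is its
critical point. Hence $A_\delta\to A$ in $H^1$.

The difference $z=u_\delta-u$ solves a Neumann problem
$-\Delta z+\mu_\delta z=f_\delta$, with a multiplier $\mu_\delta\ge0$ and
$|f_\delta|\le C_\ve(1+|\nabla u_\delta|)$. Testing with $|z|^{p-2}z$ gives
$\|\mu_\delta z\|_{L^p}\le\|f_\delta\|_{L^p}$. Taking $p=2$ and then $p=4$, we see
that $z$ is bounded in $W^{2,4}$. So $u_\delta\to u$ in $C^1(\overline\Omega)$, and
\eqref{C1} gives $G_\ve(u_\delta,A_\delta)\ge G_\ve(u,A)$ for some $\delta>0$. Every
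pair sufficiently close to $(u,A)$ in $H^1\times H^1$ is gauge equivalent to a pair
in the Coulomb gauge with $\|u'-u\|_{L^2}\le\delta$. Thus $(u,A)$ is stable.
\end{proof}

\end{document}
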